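# Perfect shields made of nonsingular isotropic materials

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any frequency we construct a lossless isotropic shell, with permittivity and permeability bounded above and below by positive constants, that transmits no electromagnetic field in either direction. Arbitrary objects and sources inside it are exactly undetectable. We also construct a uniformly elliptic scalar conductivity in three dimensions all of whose solutions are constant on a fixed ball. The proof realizes an infinite resistor network exactly as a scalar medium.

## 1. Introduction

Call a material coefficient *nonsingular* if it is real, measurable, bounded and uniformly positive. Can nonsingular materials hide arbitrary contents exactly?

**Previous results.** The exact cloaks of transformation optics [GLU, PSS, GKLU] are singular. Their nonsingular regularizations [BLZ, A+, NT], including the full and partial cloaks of Deng, Liu and Uhlmann [DLU], hide their contents approximately. The error tends to zero only as the materials degenerate.

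For rough anisotropic coefficients, individual solutions can vanish on open sets [P, M, D]. OpenAI [O] recently found two nonsingular scalar conductivities in three dimensions with the same Dirichlet-to-Neumann map. There every solution has a common average over a nested family of shrinking tori, which permits a special change of conductivity. Chen, Jiang, Liu and Tao [CJLT] obtained such pairs in $W^{s,p}$ for $sp<1/2$. To my knowledge, no nonsingular medium, even an anisotropic one, was known to hide arbitrary contents of an open set.

**New results.** Fix $0<r<R$ and let $\Sigma=B_R\setminus\overline{B_r}\subset\mathbb R^3$.

**Theorem 1.** *For every $\omega>0$ there is a nonsingular scalar $\gamma$ on $\Sigma$ with the following property. Every $L^2(\Sigma)$ solution of Maxwell's equations with $\varepsilon=\mu=\gamma$,*
$$\operatorname{curl}E=i\omega\gamma H,\qquad \operatorname{curl}H=-i\omega\gamma E,$$
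*is the sum of two solutions, the first with $\nu\times E=\nu\times H=0$ on $\partial B_r$ and the second with $\nu\times E=\nu\times H=0$ on $\partial B_R$.*

The first summand extends by zero into $B_r$, where it solves the equations of any linear medium. The second extends by zero outside $B_R$. Thus the exterior fields do not depend on the contents, and interior sources do not radiate.

**Theorem 2.** *There is a nonsingular scalar $\gamma$, equal to $1$ off $\Sigma$, such that every $u\in H^1(B_R)$ with $\operatorname{div}(\gamma\nabla u)=0$ is constant in $B_r$. Moreover $\gamma-1\in W^{s,p}(\mathbb R^3)$ whenever $s>0$, $p\ge1$ and $sp<1$.*

Hence the Dirichlet-to-Neumann map of any larger domain is unchanged when $\gamma$ is replaced in $B_r$ by an arbitrary nonsingular conductivity. This is impossible in two dimensions [AP] and for scalar $C^{1/2}$ conductivities [L].

**Theorem 3.** *For every $\omega>0$ and all small $\delta>0$ there is a nonsingular lossless anisotropic cloak on $B_2\setminus\overline{B_1}$ whose scattering amplitude is $O(\delta^3)$, uniformly in all directions and polarizations, and is exactly independent of the media and sources in $B_1$.*

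It is the contents that are exactly invisible. I do not decide whether the shell itself can also be exactly invisible. The shell is designed for one frequency, has structure at arbitrarily small scales, and has a finite but unspecified contrast.

**Method.** We divide $B_R$ into cells that shrink towards $\partial B_R$. In each cell we realize exactly a prescribed finite-dimensional space of Cauchy data (§§3–7). These spaces fit together into so many global solutions that there are no others, and all of them vanish in a hole cut out of one cell (§§8–9).

I borrow three ideas: stresses from rigidity theory [C], the approximation of networks by high-contrast media in three dimensions [CS], and the decay of minimizers with prescribed local averages [MP].

## 2. Reduction to one equation

**Proposition 4.** *There are $k_0,C>0$ such that for each real $k$ with $|k|\le k_0$ there is $\gamma:B_R\to[C^{-1},C]$, equal to $1$ on $B_r$, for which every $W\in L^2(B_R)^3$ satisfying*
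$$\operatorname{curl}W=k\gamma W,\qquad \operatorname{div}(\gamma W)=0\tag{1}$$
*vanishes in $B_r$.*

The case $k=0$ is Theorem 2, apart from the regularity, which is checked in §9.

**Proof of Theorem 1.** Fix a small $k\ne0$. The operator $T=\operatorname{curl}-k\gamma:H_0(\operatorname{curl};B_R)\to L^2$ has closed range. Indeed, write $V=\nabla p+V'$ with $p\in H^1_0$ and $\operatorname{div}(\gamma V')=0$, so that $\|V'\|\le C\|\operatorname{curl}V\|$. Testing with $\nabla p$ gives $|k|\|\nabla p\|\le C\|TV\|$. Therefore $\|\operatorname{curl}V\|\le C\|TV\|+C|k|\|\operatorname{curl}V\|$, and $T$ is bounded below.

The orthogonal complement of the range consists of the solutions of (1). By Proposition 4, the range contains every field supported in $\overline{B_r}$.

Given a solution $W$ in $\Sigma$, extend it to $H(\operatorname{curl};B_R)$ and solve $TV=\operatorname{curl}W-k\gamma W$. Then $W-V$ solves (1), vanishes in $B_r$, and has the same tangential trace as $W$ on $\partial B_R$.

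Maxwell's equations split into $\operatorname{curl}W_\pm=\pm\omega\gamma W_\pm$, where $W_\pm=E\pm iH$. Divide $\Sigma$ into two concentric shells. Use the coefficient for $k>0$ in the outer one and the coefficient for $-k$ in the inner one, both multiplied by $k/\omega$. Apply the preceding replacement to $W_+$ in the outer shell, extending by zero inwards, and to $W_-$ in the inner shell. This gives the first summand. ∎

**Proof of Theorem 3.** Take $k=\omega\delta$ and rescale. This gives a shield on $\delta/2<|x|<\delta$ with bounds independent of $\delta$. Set $\gamma=1$ elsewhere. With $G=e^{i\omega|x|}/(4\pi|x|)$, the scattering problem is
$$W_\pm=W^{\rm inc}_\pm+(\nabla\operatorname{div}\pm\omega\operatorname{curl}+\omega^2)\,G*((\gamma-1)W_\pm).$$
On $L^2(B_\delta)$ the integral operator is $-P+O(\delta)$, where $P$ is the projection onto gradients in $L^2(\mathbb R^3)$. By Lax–Milgram, $I+P(\gamma-1)$ has a uniformly bounded inverse. So a solution exists with $\|W_\pm\|_{L^1(B_\delta)}\le C\delta^3$, and this bounds the amplitude.

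The difference of two scattering solutions with any contents is outgoing. By Theorem 1, it agrees outside $B_\delta$ with a source-free solution in a lossless medium. It therefore vanishes there by Rellich's lemma.

Finally, push forward by a radial bi-Lipschitz map that takes $B_{\delta/2}$ to $B_1$ and fixes the exterior of $B_2$. This preserves exterior fields [DLU, Theorem 1.1]. ∎

From now on all fields are real. We identify $W$ with a 1-form and $\gamma W$ with a 2-form.

## 3. The cell theorem

Let $D$ be a Lipschitz domain whose closure is bi-Lipschitz equivalent to a closed ball or spherical shell. Suppose $\Gamma=\partial D$ is divided into finitely many *panels*. These are bi-Lipschitz images of $[0,1]^2$ that meet in common sides or corners, with parametrizations agreeing on common sides up to reversal. Let $\sigma$ be the measure $ds_1ds_2$ on each panel, regarded also as a positively oriented 2-form.

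Let $\mathcal T$ be the space of continuous functions on $\Gamma$ that on each panel are linear combinations of the *modes* $\cos(\pi is_1)\cos(\pi js_2)$, $0\le i,j\le2$.

A 1-form is *admissible* if it is smooth on each closed panel, its tangential components agree on common sides, and its $ds_i$ component vanishes on $s_i\in\{0,1\}$. Differentials of functions in $\mathcal T$ are admissible.

We impose the following condition on a potential $U$ and an outward flux $F$ in $\mathcal T^m$.

**(T)** There are finitely many *anchors* $Y_i$ affinely spanning $\mathbb R^m$, numbers $\kappa_{ij}=\kappa_{ji}>0$, and functions $\tau_i>0$, continuous on each closed panel, such that
$$F=\sum_i\tau_i(U-Y_i),\qquad \int_\Gamma\tau_i(U-Y_i)\,d\sigma+\sum_j\kappa_{ij}(Y_j-Y_i)=0\quad\text{for all }i.$$

Condition (T) implies that the total force $\int F\,d\sigma$ and the total torque $\int U\wedge F\,d\sigma$ vanish. We use the following standard fact.

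**(R)** On a finite affinely spanning family $Y_i$, every system of forces with zero resultant and torque has the form $\sum_js_{ij}(Y_j-Y_i)$, with $s$ symmetric and depending linearly on the forces.

This is dual to the statement that $(v_i-v_j)\cdot(Y_i-Y_j)=0$ for all $i,j$ only if $v$ is an infinitesimal rigid motion.

Consequently (T) is *stable*. It survives small uniform changes of $U,F$, and the replacement of $\sigma$ by a fine Riemann sum, provided the total force and torque still vanish. Indeed, the vectors $U-Y_i$ span $\mathbb R^m$, so a small change of $\tau$ restores the first equation. Then (R) restores the second.

**Theorem 5.** *Let $U,F\in\mathcal T^m$ satisfy (T), and let $a$ be an admissible $\mathbb R^m$-valued form with $da=F\sigma$. Suppose that $w=dU+ka$ satisfies*
$$\int_\Gamma w_i\wedge w_j=0\quad\text{for all }i,j\text{ and all }k\in\mathbb R.\tag{2}$$
*Then for all small $|k|$ there are $\gamma:D\to[C^{-1},C]$ and solutions $W_1,\dots,W_m$ of (1) in $D$ with tangential traces $w_i$ and outward fluxes $F_i\sigma$. Moreover $\|W-\nabla u\|_{L^2}\le C|k|$ for some $u$ with trace $U$ and $\|u\|_{H^1}\le C$. The constant $C$ is independent of $k$.*

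The proof occupies §§4–7. Constants may depend on the data, but not on $k$ or on the node considered.

## 4. A network with boundary data $(U,F)$

We construct a graph with conductances $c_{xy}>0$ and values $V_x\in\mathbb R^m$. The *pull* of $y$ on $x$ is $c_{xy}(V_y-V_x)$. A node is *balanced* if the pulls on it sum to zero.

**Averaging operators.** Fold the torus $(\mathbb R/2\mathbb Z)^2$ onto each panel by reflections. Admissible forms pull back to Lipschitz forms. Put $\rho_n=2^{-n}$ and $h=\rho_{n+1}$. Let $\mu_n$ be the product of two copies of the measure on $h\mathbb Z$ with Fourier transform
$$\prod_{j=0}^2\frac{\cos h\xi+\cos\pi jh}{1+\cos\pi jh}.$$
For large $n$ that measure is a symmetric probability on $\{0,\pm h,\pm2h,\pm3h\}$ with weights bounded below. Its transform vanishes at $\pi/h\pm\pi j$ for $j=0,1,2$.

Let $s$ range over the grid of spacing $\rho_n$ and $s'$ over the grid of spacing $\rho_{n+1}$. Each mode $\varphi$ then satisfies
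$$\sum_{s'}\mu_n(s'-s)\varphi(s')=\lambda_n\varphi(s),\qquad \sum_s4\mu_n(s'-s)\varphi(s)=\lambda_n\varphi(s').$$
Here $\lambda_n=1+O(\rho_n^2)$, and $\lambda_n=1$ for the constant mode.

If $U_\varphi,F_\varphi$ are the coefficients of $\varphi$ on a panel, the recurrence
$$2\lambda_nf_{n+1}+\lambda_{n-1}f_{n-1}=3f_n\tag{3}$$
has, for large $n$, a solution $f_n=U_\varphi-\rho_nF_\varphi+\rho_n^2g_n$ with $g$ bounded. Indeed, the operator acting on $g$ is a small perturbation of $4g_{n-1}-3g_n+\frac12g_{n+1}$, which is diagonally dominant, and the right side is bounded.

**Clouds.** For each panel, each level $n\ge n_0$ and each grid point $s$ of its torus, take a *cloud* of $2m$ nodes. Index them by the signed coordinate vectors $v$ and give them the values
$$V=\sum_\varphi f_n\varphi(s)+M\rho_n^2v.$$
Put $\sigma_n=\rho_n^2/(8m)$. Join $(n,s,v)$ to its *children* $(n+1,s',v)$ with conductances $\sigma_n\mu_n(s'-s)/\rho_{n+1}$. Join each pair within a cloud with conductance $\kappa_n=3\sigma_n/(4m\rho_n)$.

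The nodes of level $n>n_0$ are balanced. For the modes this is (3). The last term of $V$ produces the pull $\frac32\sigma_nM\rho_nv$ from the adjacent levels and the opposite pull within the cloud. The total pull of the children on a node is
$$\sigma_n\bigl(F(s)+O(\rho_n)\bigr).\tag{4}$$

**Joints.** For each level $n$ and each grid position on $\Gamma$, add a node with value $U-\rho_nF$. For $M$ large, this value is a barycentre of each level-$n$ cloud at that position, with weights $p_v\ge1/(4m)$. Join the new node to these clouds with conductances $\kappa_np_v/2$, and subtract $\kappa_np_vp_{v'}/2$ from the cloud conductances. The joint is balanced, and no other total pull changes.

**Anchors.** The pulls on the cloud nodes of level $n_0$ have the form (4). All other nodes are balanced. Summation by parts therefore shows that these pulls have resultant $\int F\,d\sigma=0$ and torque $\int U\wedge F\,d\sigma=0$. For $n_0$ large, stability of (T) lets us add the anchors as nodes, joined to each other and to all these cloud nodes, so that *every* node is balanced.

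Fix this graph, with distance $d$. For a node $x$ of level $n$, let $\rho_x=\rho_n$ and let $\pi(x)\in\Gamma$ be its position. For anchors put $\rho_x=1$. The degrees are bounded, $c_{xy}\asymp\rho_x$ on edges, and $\sum_x\rho_x^3<\infty$.

## 5. Cancelling errors in the network

Define the *voltage* along an edge by $e(x,y)=V_y-V_x+ka(x,y)$. Here $a(x,y)$ is the integral of $a$ along the folded segment for edges between levels, and is zero for other edges. Extend $e$ and $a$ antisymmetrically to all pairs by summing along chosen shortest paths.

Along a closed path of $n$ edges through $z$,
$$\Bigl|\sum a(x,y)\Bigr|\le C^n\rho_z^2.\tag{5}$$
If the path meets an anchor, this is trivial. Otherwise it projects to a loop of length at most $C2^n\rho_z$. The integral of $a$ over a loop is at most a constant times its length squared, by Stokes' theorem for short loops and trivially for long ones.

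For a finitely supported function $\alpha$ on the nodes, write
$$|\alpha|=\sum|\alpha_x|,\qquad e_z(\alpha)=\sum\alpha_xe(z,x),\qquad \zeta(\alpha)=\sum\alpha_x\zeta_x.$$
Let $L_z$ be the unit ball of $\mathbb R^m$ if $z$ is an anchor. Otherwise, evaluating at $\pi(z)$, let
$$L_z=\bigl\{\rho_z\bigl(t_1w(\partial_1)+t_2w(\partial_2)+t_3F\bigr)+\rho_z^2v:\ |t_i|\le1,\ |v|\le1\bigr\}.$$
By admissibility, this does not depend on the panel used.

For each node $y$ other than an anchor, fix a *chain* $y=z_0,z_1,\dots$ of successive parents ending at level $n_0$. If $y$ is a joint, first step to a cloud node.

**Lemma 6.**

(a) *Every vector in a fixed multiple of $L_z$ equals $e_z(\alpha)$ for some $\alpha$ supported within distance $3$ of $z$, with $\sum\alpha=1$ and $|\alpha|\le C$.*

(b) *If $d(z,x)\le4$, then $e(z,x)\in CL_z$.*

(c) *The voltage from $z_j$ to $y$ along the chain lies in $CL_{z_j}$.*

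*Proof.* Differences within a cloud generate the ball of radius $\rho_z^2$ with bounded coefficients. The voltages to neighbouring grid points and to the child at the same position are $\rho_zw(\partial_i)$ and $\rho_zF/2$, up to $O(\rho_z^2)$. Since $e(z,z)=0$, we can adjust $\alpha_z$ freely. This proves (a).

Since $w$ and $F$ are Lipschitz on the tori, adjacent nodes have comparable sets $L$, and edge voltages lie in $CL_z$. This gives (b). Likewise $L_{z_i}\subset C2^{i-j}L_{z_j}$ for $i\le j$, and summing gives (c). ∎

We use three kinds of objects on the graph.

* A *stress* $s$ is a real function on unordered pairs of distinct nodes. Put $\|s\|_K=\sup K^{d(x,y)}|s_{xy}|/\rho_x$.
* A *load* $f$ is an $\mathbb R^m$-valued function on the nodes. Put $\|f\|=\sup|f_x|/\rho_x^3$.
* A *test sequence* $\zeta$ satisfies $\zeta_x-\zeta_y=O(\rho_x)$ on edges, and $\zeta_x=\zeta_\Gamma(\pi(x))+O(\rho_x)$ for a continuous function $\zeta_\Gamma$.

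Write
$$\Lambda_s(\zeta)=\sum_{\{x,y\}}s_{xy}\,e(x,y)(\zeta_y-\zeta_x),\qquad f(\zeta)=\sum_xf_x\zeta_x.$$
For $K$ large, these sums converge absolutely when the norms are finite.

Fix one cloud of level $n_0$. For a skew matrix $\Theta$, let $f_\Theta$ be the load equal to $\Theta v$ at its node $v$ and zero elsewhere. Then
$$\sum_xf_{\Theta,x}=0,\qquad\sum_xf_{\Theta,x}\otimes V_x=2M\rho_{n_0}^2\Theta.\tag{6}$$

Let $X_0$ be the finite set of nodes within distance $4$ of the anchors. Fix a power of two $n_1\ge\max(8,\operatorname{diam}X_0)$. A pair is *short* if its distance is at most $n_1$. A stress is *short* if it is supported on short pairs.

**Lemma 7.** *There is $K$ such that the following hold for small $|k|$.*

(i) *There is a short stress $c^*$, with $c^*_{xy}\asymp\rho_x$ on all short pairs, such that*
$$\Lambda_{c^*}(\zeta)=\int_\Gamma F\zeta_\Gamma\,d\sigma+f^*(\zeta),\qquad\|f^*\|\le C|k|.\tag{7}$$

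(ii) *If $\|s\|_K+\|f\|<\infty$ and $\sum f_x=0$, there are a short stress $S$ and a skew matrix $\Theta$ with*
$$\Lambda_s+f=\Lambda_S+f_\Theta,\qquad \|S\|_K+|\Theta|\le C(\|s\|_K+\|f\|).$$
*They depend linearly on $(s,f)$, and continuously under bounded pointwise convergence.*

*Proof.* Let $\alpha,\beta$ have zero sums and be supported within distance $n$ of $z$. Put $(\alpha\odot\beta)_{xy}=\alpha_x\beta_y+\alpha_y\beta_x$. Replace $e(x,y)$ by $e(z,y)-e(z,x)$ using (5), and expand:
$$\Lambda_{\alpha\odot\beta}(\zeta)=-e_z(\alpha)\zeta(\beta)-e_z(\beta)\zeta(\alpha)+f'(\zeta),\qquad\sum|f'_x|\le|k|C^n\rho_z^2|\alpha||\beta|.\tag{8}$$
The load $f'$ is carried by the supports of $\alpha$ and $\beta$.

(i) The original conductances satisfy (7), by summation by parts and (4). The form $a$ contributes loads $O(|k|\rho_x^3)$ and no boundary term, because it is Lipschitz and $\mu_n$ is symmetric.

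Put $c_z=\sum_xc_{zx}$ and $\alpha^z=\delta_z-\sum_x(c_{zx}/c_z)\delta_x$. Testing (7) with $\delta_z$ gives $e_z(\alpha^z)=O(|k|\rho_z^2)$. So by (8), the partial star–mesh transformation
$$c\longmapsto c+\tfrac18\sum_zc_z\,\alpha^z\odot\alpha^z,\qquad\text{that is,}\qquad c_{xy}\longmapsto\tfrac12c_{xy}+\tfrac14\sum_z\frac{c_{xz}c_{zy}}{c_z},$$
preserves (7). It doubles the range on which the conductances are comparable to $\rho_x$. Repeat it $\log_2n_1$ times.

(ii) *Long pairs.* Let $d(x,y)=n>n_1$. On a shortest path, take $z$ at distance $4$ from $x$ and $z'$ at distance $4$ from $y$. Lemma 6 gives a zero-sum $\alpha=\delta_x-\alpha'$ with $e_z(\alpha)=0$ and $|\alpha|\le C$, where $\alpha'$ is supported within distance $3$ of $z$. Choose $\beta=\delta_y-\beta'$ likewise at $z'$.

The stress $\alpha\odot\beta$ equals $1$ on $\{x,y\}$, and all its other pairs have distance less than $n$. By (8), its functional is a load of size at most $|k|C^n\rho_x^2$. By induction on $n$, the unit stress on $\{x,y\}$ is equivalent to a short stress of total mass at most $C^n$ plus a load of total mass at most $|k|C^n\rho_x^2$. Both are supported within distance $Cn$ of $x$. For large $K$ these replacements can be summed against $s$.

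*Loads.* Consider $f_y$ and the chain $(z_j)$ of $y$. Put $\alpha^0=\delta_y$. By Lemma 6, represent the voltage from $z_j$ to $y$ as $e_{z_j}(\alpha^j)$. Then $\beta^j=\alpha^j-\alpha^{j+1}$ has zero sum, $|\beta^j|\le C$, and $e_{z_j}(\beta^j)=O(|k|\rho_{z_j}^2)$.

On a cloud at $z_j$ choose a zero-sum $\tilde\alpha^j$, linear in $f_y$, with $e_{z_j}(\tilde\alpha^j)=-f_y$ and $|\tilde\alpha^j|\le C|f_y|/\rho_{z_j}^2$. By (8), the functional of $\tilde\alpha^j\odot\beta^j$ is $f_y\zeta(\beta^j)$, up to a load $O(|k||f_y|)$ near $z_j$. The sum over $j$ telescopes and moves $f_y$ into $X_0$.

The nodes whose chains pass through $z$ satisfy $\sum\rho_y^3\le C\rho_z^3$. Summing over $y$ therefore gives a short stress of norm at most $C\|f\|$ and an error load of norm at most $C|k|\|f\|$.

*The remainder.* The load on $X_0$ has resultant $O(|k|\|f\|)$, which we move into the error. Subtract the load $f_\Theta$ with the same torque, using (6). By (R), the rest comes from a short stress, up to another error of relative size $O(k)$.

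We have obtained the required identity up to a zero-sum load of norm at most $C|k|(\|s\|_K+\|f\|)$. Iterating removes it by a Neumann series. All sums converge absolutely, uniformly on bounded sets, which gives the continuity. ∎

## 6. From the network to a scalar medium

**Geometry.** Fix a bi-Lipschitz collar of $\Gamma$ and a Whitney decomposition of $D$, with the graph distance of touching cubes. Assign to $x$ a cube $Q_x$ containing the collar point $(\pi(x),\rho_x)$, and assign the anchors to a fixed cube. The joints connect the folds and the panels at every level, so $x\mapsto Q_x$ is a quasi-isometry. The cube $Q_x$ has size comparable to $\rho_x$. Below, "near" means within bounded Whitney distance.

Embed the graph of short pairs in $D$ by polygonal arcs, disjoint except at common endpoints, each near the cubes of its endpoints. Here dimension three is essential. To obtain uniform geometry, route each arc through a bounded chain of cubes and choose its crossing points from a fixed finite set on each face. Then only finitely many connection patterns must be realized inside a cube.

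Divide each Whitney cube into $N^3$ equal cubes. Enlarge these by a fixed factor slightly greater than $1$ to obtain open *bricks*. For a fixed large $N$, the embedding yields connected unions of boundedly many bricks of two kinds:

* a *bead* for each node, the beads having disjoint closures;
* a *wire* for each short pair, overlapping its two beads and with closure disjoint from those of all other beads and wires.

Beads are *pieces* of class $0$, and wires are pieces of class $1$. Regard every brick as a piece of one of finitely many further classes. Arrange that pieces of the same class have disjoint closures and that each overlaps a piece of lower class. For this, order the bricks by their distance to the beads and then by a proper colouring.

Let $O_l$ be the union of the pieces of class at most $l$. Any locally finite union of bricks is locally Lipschitz, because bricks whose closures share a point have a common interior point. There are finitely many local configurations up to scaling. Thus the Poincaré and extension constants below are uniform.

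**The medium.** Let $\mathcal C$ be the set of short stresses with $c^*/2\le c\le2c^*$. For $c\in\mathcal C$ and small $\eta>0$, put
$$\gamma=\eta^{l-1}\quad\text{on }O_l\setminus O_{l-1}\quad(l\neq1).$$
On the wire $xy$, outside the beads, put $\gamma=c_{xy}/\operatorname{cap}_{xy}\asymp1$. Here $\operatorname{cap}_{xy}\asymp\rho_x$ is the least Dirichlet integral of a function on the wire and its two beads that equals $1$ on one bead and $0$ on the other.

Choose a Lipschitz partition of unity $\chi_x$ with $\chi_x=1$ on bead $x$, support near $Q_x$, and $|\nabla\chi_x|\le C/\rho_x$. Let $Z\subset H^1_0(D)$ consist of the functions with zero mean on every bead. In $L^2(D,\gamma\,dx)^3$, let $\mathcal P$ be the orthogonal projection onto $\nabla Z$, and put
$$\mathcal R=I-\mathcal P,\qquad G_x=\mathcal R\nabla\chi_x,\qquad\hat c_{xy}=-\langle G_x,G_y\rangle_\gamma.$$

**Lemma 8.** *There are $d_0$, independent of $\eta$, and $\epsilon(\eta)\to0$ such that for all Whitney cubes $Q,Q'$,*
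$$\|1_{Q'}\mathcal R1_Q\|_{L^2(\gamma)\to L^2(\gamma)}\le\epsilon^{(d(Q,Q')-d_0)_+}.\tag{9}$$
*Moreover $\|\hat c-c\|_K\to0$ as $\eta\to0$. Both statements are uniform in $c\in\mathcal C$.*

*Proof.* Constants in this proof are independent of $\eta$. Suppose $z\in Z$ is orthogonal in energy to all elements of $Z$ supported near a piece $P$ of class $l$. Let $\mathcal E$ be its $\gamma$-energy near $P$, and $\mathcal E_j$ the part of that energy in $O_j$, with $\mathcal E_{-1}=0$.

Take a cutoff $\chi$ supported near $P$, equal to $1$ on $P$ and to $0$ on the other pieces of class $l$. Each piece is connected to a bead through pieces of decreasing class, and $z$ has zero bead means. Poincaré's inequality therefore gives
$$\eta^{j-1}\int_{O_j}\bigl(|\nabla(\chi z)|^2+\rho^{-2}|\chi z|^2\bigr)\le C\mathcal E_j\qquad(j\le l),$$
where $\rho$ is the local scale.

Extend $\chi z|_{O_l}$ to a function $v$ supported near $P$. Its $\gamma$-energy outside $O_l$ is at most $C\eta\mathcal E$. Subtract multiples of the $\chi_x$ to remove its bead means. This correction also has energy at most $C\eta\mathcal E$, by the case $j=0$ and because $\nabla\chi_x=0$ on all beads. Testing against the result gives
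$$\int_P\gamma|\nabla z|^2\le C\mathcal E_{l-1}+C\eta^{1/2}\mathcal E.$$
Induct over the finitely many classes. The energy on a Whitney cube is then at most $C\eta^{1/2}$ times the energy on a neighbourhood of fixed radius. Iterating this estimate for $\nabla z=\mathcal P(1_QG)$ proves (9).

Since $\|\nabla\chi_x\|_\gamma^2\le C\rho_x$, estimate (9) controls $\hat c_{xy}$ as required beyond a fixed distance.

For the remaining pairs, let $\theta_x$ equal $1$ on bead $x$, equal $0$ on the other beads, and minimize the energy on the wires. Extend it with support near $Q_x$. Then $G_x=\mathcal R\nabla\theta_x$. For $z\in Z$,
$$|\langle\nabla\theta_x,\nabla z\rangle_\gamma|\le C(\eta\rho_x)^{1/2}\|\nabla z\|_\gamma.$$
Off $O_1$ this holds because $\gamma\le\eta$. On the wires, minimality lets us replace $z$ by a local extension of $z|_{O_0}$, whose Dirichlet integral is at most $C\eta\|\nabla z\|_\gamma^2$. Consequently
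$$\hat c_{xy}=-\langle\nabla\theta_x,\nabla\theta_y\rangle_\gamma+O(\eta\rho_x)=c_{xy}+O(\eta\rho_x).\qquad∎$$

## 7. Proof of Theorem 5

Fix $\eta$ small. Constants may now depend on $\eta$, and $k$ will be chosen afterwards.

**A reference field.** Put
$$W^0=\sum_{x,y}\chi_x\,e(x,y)\nabla\chi_y=\nabla u^0+kA^0,\qquad u^0=\sum_xV_x\chi_x,\qquad A^0=\sum_{x,y}\chi_x\,a(x,y)\nabla\chi_y.$$
The function $u^0$ is Lipschitz with trace $U$. Both $A^0$ and $\operatorname{curl}A^0$ are bounded, the latter by (5).

The tangential trace of $A^0$ is $a$. To see this, use the Poincaré lemma to write $a=dg_x+O(\rho_x)$ within distance $C\rho_x$ of $\pi(x)$, with $g_x(\pi(x))=0$. Pull $a$ and $g_x$ back to the collar. On overlapping supports we have $g_x-g_y=a(x,y)+O(\rho^2)$, where $\rho=\operatorname{dist}(\cdot,\Gamma)$. Hence
$$A^0=a-\nabla\Bigl(\sum_x\chi_xg_x\Bigr)+O(\rho)$$
near $\Gamma$. The function in parentheses is Lipschitz and vanishes on $\Gamma$. The remainder is $O(\rho)$ with bounded curl, so it has zero tangential trace.

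**A vector potential.** For $i=0,1$, let $\mathcal M_i$ be the space of fields whose root mean square on each Whitney cube is $O(\rho^i)$. By (9), $\mathcal R$ is bounded on both spaces.

There is a linear operator $\mathcal A$, bounded on $L^2$ and from $\mathcal M_0$ to $\mathcal M_1$, with the following property. If $B$ is divergence free with zero normal trace, then $\mathcal AB\in H_0(\operatorname{curl})$ and $\operatorname{curl}\mathcal AB=B$.

To construct it, take $\int_0^t\iota_{\partial_t}B\,dt'$ in collar coordinates and multiply by a cutoff equal to $1$ near $\Gamma$. Cauchy–Schwarz gives the bounds. For $B$ as above, the remaining flux is divergence free, is given by an $L^2$-bounded expression in $B$, and is supported in a fixed simply connected Lipschitz domain $D'\Subset D$. Add its standard potential in $H_0(\operatorname{curl};D')$, projecting first if $B$ is arbitrary.

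**The fixed point.** For $c\in\mathcal C$ and skew $\Theta$ with $|\Theta|\le1$, solve
$$W=\mathcal R\bigl(W^0+k\mathcal A(\gamma W-J_\Theta-\operatorname{curl}A^0)\bigr).\tag{10}$$
Here $J_\Theta$ is a compactly supported $L^2$ field, linear in $\Theta$, with $\int J_\Theta\cdot\nabla\zeta=f_\Theta(\zeta)$, where $\zeta_x$ denotes the mean of $\zeta$ on bead $x$. For small $|k|$, equation (10) is a contraction in both $\mathcal M_0$ and $L^2$. If $u\in u^0+Z$ satisfies $\nabla u=\mathcal R\nabla u^0$, then $W=\nabla u+O(k)$ in $L^2$.

Let $\zeta$ be Lipschitz on $\overline D$. Its bead means form a test sequence, and $\zeta-\sum\zeta_x\chi_x\in Z$. We claim that
$$\int_D\gamma W\cdot\nabla\zeta=\Lambda_{\hat c}(\zeta)+f(\zeta),\qquad\|f\|\le C|k|,\tag{11}$$
with $f$ independent of $\zeta$.

The left side equals $\langle W,\sum_y\zeta_yG_y\rangle_\gamma$. Consider a Whitney cube $Q$ near a node $z$. By (5), (9) and (10),
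$$W=\sum_xe(z,x)G_x+O(|k|\rho_z)$$
in mean square on $Q$. Since $\sum G_x=0$, the main term contributes
$$-\sum_{\{x,y\}}\bigl(e(z,y)-e(z,x)\bigr)(\zeta_y-\zeta_x)\int_Q\gamma\,G_x\cdot G_y.$$
Replace the first factor by $e(x,y)$, using (5). The errors form a load of size at most $C|k|\rho_z^3(C_1\epsilon)^{d(z,y)/C_1}$ at $y$, with $C_1$ independent of $\eta$. Summing over $Q$ proves (11). Taking $\zeta=1$ in (7) and (11) shows that $f^*$ and $f$ have zero sum.

Apply Lemma 7(ii) to $(\hat c-c,\ f+f^*)$, obtaining $(S,\Theta')$. By Lemma 8, the map
$$(c,\Theta)\longmapsto(c^*-S,\Theta')$$
sends $\mathcal C\times\{|\Theta|\le1\}$ into itself if first $\eta$ and then $|k|$ are small.

This set is convex and compact in the product topology, and the map is continuous. Indeed, pointwise convergence of $c$ gives bounded pointwise convergence of $\gamma$, hence strong convergence of $\mathcal R$ and $W$. Pointwise convergence of $\hat c$ follows, as does that of $f$, by (11) with $\zeta=\chi_x$. The Schauder–Tychonoff theorem gives a fixed point.

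At the fixed point, (7) and (11) yield
$$\int_DB\cdot\nabla\zeta=\int_\Gamma F\zeta\,d\sigma,\qquad B=\gamma W-J_\Theta.$$
Thus $B-\operatorname{curl}A^0$ is divergence free with zero normal trace. By (10), $\operatorname{curl}W=kB$ and $W$ has tangential trace $w$.

**Vanishing of $\Theta$.** The matrix $\int B_i\cdot W_j$ is symmetric. For $k\ne0$ this follows from (2) and Green's formula. For $k=0$ it equals $\int F_iU_j\,d\sigma$, which is symmetric by (T). Therefore $\int J_{\Theta,i}\cdot W_j$ is symmetric.

Since $u$ has bead means $V_x$, formula (6) shows that this last matrix equals $2M\rho_{n_0}^2\Theta+O(|k||\Theta|)$. As $\Theta$ is skew, it vanishes for small $|k|$. Hence $B=\gamma W$. ∎

## 8. Assembling the cells

### Cells, windows and cables

Triangulate $B_R$ by coning the subdivided faces of its Whitney cubes, and then the cubes, from their centres. There are finitely many vertex stars up to translation and dilation. Let $\phi_p$ be the barycentric coordinate of the vertex $p$, and put
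$$D_p=\{\phi_p=\max_q\phi_q\},\qquad\ell_p=\operatorname{diam}D_p.$$
Each cell $D_p$ is a polyhedron, star-shaped with respect to a ball. At most four cells meet at a point. Two cells meet exactly when their vertices are neighbours, and then they share a disc $\Gamma_{pq}$. For neighbours put $c_{pq}=|p-q|$.

In a tetrahedron $pqrs$, the part of $\Gamma_{pq}$ is a panel with coordinates $(\phi_r/\phi_p,\phi_s/\phi_p)$. Subdivide all panels by one sufficiently fine uniform grid. In the interior of each $\Gamma_{pq}$ choose:

* two panels $P_{pq}$ and $P_{qp}$, called *windows*;
* for each neighbour $r$ of $q$, a pair of adjacent panels, called a *cable* from $q$ to $p$, and likewise with $p,q$ exchanged.

Choose them well separated, so that the panels outside the cables remain connected through their sides. The windows will carry the main current. The cables will tell each cell the currents of its neighbours.

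Remove a small cube, the *hole*, from the interior of one cell. Its six faces are panels, and all data on them will be zero. Apply a diffeomorphism of $B_R$, equal to the identity near $\partial B_R$, so that the hole contains $\overline{B_r}$. This changes only finitely many cells.

### Cochains as forms

On a panel $P$ put
$$S_i=\tfrac12(1-\cos\pi s_i),\qquad T_i=s_i-\tfrac1{2\pi}\sin2\pi s_i,\qquad b_P=4\sin^2\pi s_1\,\sin^2\pi s_2.$$
Extend $b_P$ by zero, so that $b_P\in\mathcal T$ and $\int b_P\,d\sigma=1$.

Identify a function on the corners with its interpolant that is bilinear in $S_1,S_2$. Identify a cochain $A$, with values $A_b,A_t,A_l,A_r$ on the bottom, top, left and right sides, with the form
$$\bigl((1-S_2)A_b+S_2A_t\bigr)dS_1+\bigl((1-S_1)A_l+S_1A_r\bigr)dS_2+J\bigl((T_1-S_1)dT_2-(T_2-S_2)dS_1\bigr),$$
where $J=A_b+A_r-A_t-A_l$. This form is admissible, and its differential is $Jb_P\,ds_1\wedge ds_2$. The identifications commute with $d$ on corner functions.

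Put $\beta_{pq}=\frac12(b_{P_{pq}}+b_{P_{qp}})$. Consider vectors $y_p=(y_{pq})_q$ with
$$\sum_qc_{pq}y_{pq}=0.\tag{12}$$
Choose a cochain $A_p$ on $\partial D_p$, linear in $y_p$ and zero on all sides of cable panels, such that
$$dA_p=\sum_qc_{pq}y_{pq}\beta_{pq}\,\sigma,\qquad\int A_p(y_p)\wedge A_p(y_p')=0.\tag{13}$$
The first condition is met by routing the flux through panels outside the cables.

For the second, call the integral $\Omega(y_p,y'_p)$. Choose linear functions $x_q$ with $\sum_qx_q(y_p)c_{pq}y'_{pq}=\frac12\Omega(y_p,y_p')$. Add to $A_p$ the differential of the corner function equal to $x_q(y_p)$ on the windows of $\Gamma_{pq}$ and zero at other corners. By Stokes' theorem, this cancels $\Omega$.

If $y_{pq}=-y_{qp}$, then $A_q-A_p$ is closed on $\Gamma_{pq}$. Define a corner function $g_{pq}$ there by
$$dg_{pq}=A_q-A_p,\qquad\int g_{pq}\beta_{pq}\,d\sigma=0.$$
It is linear in $(y_p,y_q)$ and constant on each cable.

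For the cable $(P,P')$ from $q$ to $p$ with index $r$, put
$$\psi^p_{qr}=d(b_P-b_{P'})+kc_{pq}\alpha.$$
Here $\alpha$ is the cochain on the common side with $d\alpha=(b_P-b_{P'})\sigma$ in the orientation of $\partial D_p$.

### The data of one cell

The parameters of cell $p$ are a vector $y_p$ satisfying (12) and independent numbers $\xi_{qr}$, one for each incoming cable. Global solutions will have $\xi_{qr}=\lambda y_{qr}$, for a fixed small $\lambda>0$. For general parameters, define $g_{pq}$ by first projecting $(y_p,\xi_q/\lambda)$ linearly onto the space of pairs on which it was defined.

At a corner $v$ belonging to $n_v$ cells, put
$$u_p(v)=\frac1{n_v}\sum_{q\ne p:\ v\in D_q}\bigl(y_{pq}+kg_{pq}(v)\bigr).$$
The boundary form is
$$w_p=du_p+kA_p+\sum_q\frac{y_{pq}}{10}\,d(b_{P_{pq}}-b_{P_{qp}})+\sum_{q,r}\xi_{qr}\psi^p_{qr}+\lambda\sum_{q,r}y_{pr}\psi^q_{pr}.\tag{14}$$
It is linear in the parameters, so we view it as taking values in their dual space $\mathbb R^m$. Write $w_p=dU+ka$, where $U$ is the evident primitive at $k=0$, and define $F$ by $da=F\sigma$.

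**Lemma 9.** *For small $\lambda>0$, these data satisfy (2) and (T).*

*Proof.* The first three terms of (14) vanish on the cables. On each cable, $w_p$ is a multiple of one fixed form. So the cables contribute nothing to (2).

Write the first three terms as $dU'+kA_p$. Then $\int U'\beta_{pq}\,d\sigma=y_{pq}/2$. By (13) and Stokes' theorem, the wedge integral for two parameter values is
$$\tfrac k2\sum_qc_{pq}(y'_{pq}y_{pq}-y_{pq}y'_{pq})=0.$$
This proves (2). Its term linear in $k$ shows that the torque vanishes, and the total force vanishes because $F\sigma=da$.

By stability it suffices to prove (T) at $\lambda=0$, where $U$ and $F$ still make sense. Regard $y_{pq}$ and $\xi_{qr}$ as vectors in $\mathbb R^m$. By (12), the simplex $\Delta=\operatorname{conv}\{y_{pq}\}$ contains $0$ in its relative interior. The data are:

* On the windows of $\Gamma_{pq}$: $U=\theta y_{pq}$ and $F=5c_{pq}|\theta-\frac12|y_{pq}$, with $\frac1{10}\le\theta\le\frac9{10}$.
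* On the two panels of an incoming cable: $U=\frac12y_{pq}\pm b\,\xi_{qr}$ and $F=\pm c_{pq}b\,\xi_{qr}$, with $0\le b\le4$.
* Elsewhere: $U\in\frac34\Delta$ and $F=0$.

Take as anchors $0$, $\frac12y_{pq}$, $\frac45y_{pq}$ and $\frac12y_{pq}\pm2\xi_{qr}$. We first satisfy (T) with nonnegative weights.

On the windows, give the anchor $\frac45y_{pq}$ the weight $c_{pq}(\theta-\frac45)_+$. The rest of $F$ is a nonnegative multiple of $U$; assign it to the anchor $0$. On the cables, give $\frac12y_{pq}\pm2\xi_{qr}$ the weight $c_{pq}(b-2)_+$, and assign the rest to $\frac12y_{pq}$.

Balance the outer anchors by edges to $\frac12y_{pq}$, and balance $\frac12y_{pq}$ by an edge to $0$. The two halves of each cable cancel. At $0$, both the direct pulls and the edge pulls sum to zero by (12). Thus $0$ and the $\frac12y_{pq}$ are balanced by anchor edges alone. Apply a partial star–mesh transformation at $0$, then at each $\frac12y_{pq}$, then at $0$ again. This makes every $\kappa_{ij}$ positive without changing any total pull.

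At each point of the boundary, $U-tF$ lies in the interior of the convex hull of the anchors for some $t>0$. Hence $F=\sum\tau_i'(U-Y_i)$ with all $\tau'_i>0$. By a partition of unity, $\tau'$ can be chosen continuous on each panel. Replace $\tau$ by a convex combination with a small proportion of $\tau'$, and rebalance the anchors using (R). ∎

The choices above can be made so that, after rescaling the cells to unit size, only finitely many sets of data occur. Rescaling replaces $k$ by $k\ell_p$. Theorem 5 therefore applies in every cell, with common constants and a common $k_0$. Put $\gamma=1$ in the hole. This defines a nonsingular $\gamma$ on $B_R$.

## 9. Proof of Proposition 4

We construct a solution for every boundary potential and then show that there are no others.

**The network equation.** Let $\mathcal H$ be the Hilbert space of antisymmetric edge functions with $\|y\|^2=\sum c_{pq}y_{pq}^2<\infty$. Let $\Pi$ be the orthogonal projection onto those satisfying (12) at every vertex. Write $(dh)_{pq}=h_q-h_p$.

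The kernel of $\Pi$ is the closure of the differentials of finitely supported functions. Hardy's inequality for piecewise linear interpolants shows that each element of this kernel is $dh$ with $\sum\ell_ph_p^2<\infty$.

For a divergence-free $B\in L^2(B_R)^3$, let $\mathcal KB$ be its vector potential orthogonal to all gradients. The operator $\mathcal K$ is bounded on $L^2$.

Given $y\in\Pi\mathcal H$, extend each $A_p$ into its cell using a collar and a cutoff. By (13), the curls of these extensions form a locally bounded, divergence-free field $B$ with $\|B\|_{L^2}\le C\|y\|$. Interior elliptic regularity makes $\mathcal KB$ locally bounded. On $D_p$, with the hole filled in, we can therefore write
$$\mathcal KB-A_p=\nabla\varphi_p,$$
with $\varphi_p$ Lipschitz and of mean zero. On $\Gamma_{pq}$,
$$\varphi_p-\varphi_q=g_{pq}+t_{pq},\qquad t_{pq}=\int(\varphi_p-\varphi_q)\beta_{pq}\,d\sigma.$$
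The scaled trace inequality gives $\|t(y)\|\le C\|y\|$.

Let $f\in H^1(B_R)$ be harmonic, and let $h^0_p$ be its mean on $D_p$. Then $\|dh^0\|\le C\|\nabla f\|$. For small $|k|$, solve
$$y=\Pi\bigl(dh^0+k\,t(y)\bigr)$$
by a Neumann series. Then $\|y\|\le C\|\nabla f\|$, and
$$y-kt=dh,\qquad\sum_p\ell_p|h_p-h^0_p|^2<\infty.\tag{15}$$

**Gluing.** Give cell $p$ the parameters $y_p$ and $\xi_{qr}=\lambda y_{qr}$. By (15),
$$y_{pq}+kg_{pq}=(k\varphi_p-h_p)-(k\varphi_q-h_q).$$
Hence $u_p-u_q=y_{pq}+kg_{pq}$ on $\Gamma_{pq}$, and $du_p+kA_p=du_q+kA_q$ there. The other terms of (14) agree by construction. Thus the tangential traces match across every face, and so do the fluxes.

The cell solutions, extended by zero in the hole, therefore glue to a solution $W_f$ of (1) in $B_R$. It is linear in $f$, vanishes in $B_r$, and satisfies $\|W_f\|_{L^2}\le C\|y\|$.

**The boundary value.** In each cell take the function $u$ given by Theorem 5 and add $h_p$. Subtract a Lipschitz extension of the corner function $\frac{k}{n_v}\sum_{q\ne p:\,v\in D_q}t_{pq}$, chosen to vanish near the hole. By (15), the resulting functions agree across all faces. Extended by a constant in the hole, they define $u\in H^1(B_R)$ with
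$$\|W_f-\nabla u\|_{L^2}\le C|k|\|\nabla f\|_{L^2},\qquad\sum_p\ell_p^{-2}\|u-h_p\|^2_{L^2(D_p)}<\infty.\tag{16}$$
By (15), (16) and Poincaré's inequality, $(u-f)/\operatorname{dist}(\cdot,\partial B_R)\in L^2$. Hence $u-f\in H^1_0(B_R)$.

**There are no other solutions.** Every solution of (1) has the orthogonal decomposition $W=\nabla v+k\mathcal K(\gamma W)$. Let $\Phi(W)\in H^{1/2}(\partial B_R)/\mathbb R$ be the trace of $v$. If $\Phi(W)=0$, then
$$\int\gamma|W|^2=k\int\gamma W\cdot\mathcal K(\gamma W)\le C|k|\int\gamma|W|^2.$$
So $\Phi$ is injective for small $|k|$.

By (16), the map $f|_{\partial B_R}\mapsto\Phi(W_f)$ is $I+O(k)$, and is therefore onto. Every solution thus equals some $W_f$ and vanishes in $B_r$. ∎

**Regularity in Theorem 2.** The coefficient is locally constant away from the faces of bricks and cells. In a cell of size $\ell\ge t$, the points within distance $t$ of these faces have volume at most $C\ell^2t(1+\log(\ell/t))$. The cells of each dyadic size satisfy $\sum\ell_p^2\le C$, and the cells smaller than $t$ have total volume $O(t)$. Hence, for small $|h|$,
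$$\|\gamma(\cdot+h)-\gamma\|_{L^p}^p\le C|h|\log^2(1/|h|).$$
This gives $\gamma-1\in W^{s,p}$ for $sp<1$. ∎
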